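\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm,mathrsfs,enumerate,fullpage}
\usepackage[bookmarksnumbered=true]{hyperref}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\CR}{CR}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\Fill}{fill}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\DD}{\mathbb{D}}
\theoremstyle{plain}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{remark}{Remark}
\newtheorem{question}{Question}

\title{A shape theorem for 2D critical first-passage percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study first-passage percolation (FPP) on the square and triangular lattices when each passage time vanishes with the critical probability $1/2$. Let $B(t)$ be the set of sites reached from the origin by time $t$. We prove that whenever $B(t)$ stays finite, the filled ball divided by its radius converges in distribution as $t\to\infty$. The limit is the hull of a planar Brownian loop, biased by its area and seen from a uniform point. It depends neither on the lattice nor on the law of the passage times, and no moment or regularity condition is needed. This gives the critical counterpart of the Cox--Durrett shape theorem, which Yao (2018) asked for. The proof combines a near-critical comparison with Bernoulli passage times, an anti-concentration argument across scales, and the conformal invariance of critical percolation. We also identify the logarithmic time constant of critical Bernoulli FPP on the square lattice.

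\textbf{Keywords}: first passage percolation; critical percolation; shape theorem; Brownian loop; conformal invariance

\textbf{AMS 2020 Subject Classification}: 60K35, 82B43, 60J67
\end{abstract}

\maketitle

\section{Introduction}
\subsection{The model}
We consider bond FPP on $\mathbb{Z}^2$ and site FPP on the triangular lattice $\mathbb{T}$, both embedded in $\mathbb{C}$ with edges of length 1. The edges of $\mathbb{Z}^2$, or the sites of $\mathbb{T}$, carry i.i.d.\ passage times in $[0,\infty)$ with distribution function $F$. The passage time of a path is the sum of these variables along it, and $T(A,B)$ is the infimum over paths meeting both $A$ and $B$. The \textbf{ball} at time $t$ is the set of sites
\[
B(t):=\{v:T(0,v)\leq t\}.
\]
See \cite{ADH17} for background. Both lattices have percolation threshold $1/2$. If $F(0)<1/2$ and a moment condition holds, then $B(t)/t$ approaches a deterministic compact convex set \cite{CD81,Kes86}. This set depends on $F$ and is not known explicitly. If $F(0)>1/2$, the ball becomes infinite in finite time.

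The remaining case $F(0)=1/2$ is \textbf{critical FPP}. Damron, Lam and Wang \cite{DLW17} showed on $\mathbb{Z}^2$ (see \cite{DHL23} for $\mathbb{T}$) that the critical ball is almost surely finite at all times if and only if
\begin{equation}\label{div}
\sum_{k\geq2}F^{-1}(1/2+2^{-k})=\infty,
\end{equation}
where $F^{-1}(u):=\inf\{x:F(x)\geq u\}$. The basic example is \textbf{Bernoulli FPP}, with passage times 0 and 1.

Much is known about the size of the critical ball. Logarithmic growth of Bernoulli passage times goes back to \cite{CCD86}, and central limit theorems were proved in \cite{KZ97,DLW17}. Write $\Lambda_n:=[-n,n]^2$. For critical Bernoulli FPP on $\mathbb{T}$, Yao \cite{Yao14,Yao18} proved that
\begin{equation}\label{yao}
\lim_{n\to\infty}\frac{T(0,\partial\Lambda_n)}{\log n}=\frac{1}{2\sqrt3\pi}\quad\mbox{a.s.},
\end{equation}
and in \cite{Yao19} he carried such asymptotics into the slightly supercritical regime. Damron, Hanson and Lam \cite{DHL23} showed that for general critical $F$ the limit in \eqref{yao} is multiplied by $\inf\{x>0:F(x)>1/2\}$.

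Much less is known about the shape. Yao \cite{Yao21} proved that the subcritical Bernoulli limit shape on $\mathbb{T}$ becomes a disk as $F(0)\nearrow1/2$. In Section 4 of \cite{Yao18} he asked whether there is a shape theorem at criticality. For Bernoulli FPP on $\mathbb{T}$ he related the boundary of the ball to cluster boundary loops by color switching, and predicted that it looks like a typical CLE$_6$ loop. Color switching does not apply to other passage times or to $\mathbb{Z}^2$. Here we prove a shape theorem for both lattices and for every critical distribution whose ball stays finite.

\subsection{Main results}
For compact $X\subset\mathbb{C}$, let $N_r(X)$ be its closed $r$-neighborhood, let $\rad X:=\max_{z\in X}|z|$, and let $\Fill X$ be the union of $X$ and the bounded components of its complement. We call $X$ \textbf{full} if $\Fill X=X$. Put $\langle X\rangle:=\Fill N_1(X)$. The \textbf{filled ball} is
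\[
H(t):=\langle B(t)\rangle .
\]
Let $\mathcal{K}$ be the space of compact connected sets $X\ni0$ with $\rad X=1$. It is compact in the Hausdorff metric. We extend any function $\varphi$ on $\mathcal{K}$ to sets of other radii by $\varphi(X):=\varphi(X/\rad X)$.

Let $\mathcal{B}$ be the filled range of a planar Brownian bridge from 0 to 0 of duration 1. Its expected area is $\pi/5$ \cite{GT06}. Define a probability measure $\nu$ on $\mathcal{K}$ by
\begin{equation}\label{nu}
\nu(\varphi):=\frac5\pi\,\EE\int_{\mathcal{B}}\varphi(\mathcal{B}-w)\,d^2w .
\end{equation}

\begin{theorem}\label{main}
Consider FPP on $\mathbb{Z}^2$ or $\mathbb{T}$ with $F(0)=1/2$. Assume that $B(t)$ is almost surely finite for all $t$. Then
\[
\frac{H(t)}{\rad H(t)}\stackrel{d}{\longrightarrow}\nu\quad\mbox{as }t\to\infty,
\]
with respect to the Hausdorff metric.
\end{theorem}

\begin{remark}
The critical limit shape is thus random, universal and explicit. Its law is rotation invariant, and its boundary is a Jordan curve of dimension $4/3$ \cite{LSW01,Wer08}. By \eqref{nu}, given the limit shape up to translation and scaling, the source of the growth is uniformly distributed in it.
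\end{remark}

\begin{remark}
Conformal invariance enters only through Theorem \ref{CI} below. On $\mathbb{T}$ this is a classical result \cite{Smi01,CN06}. On $\mathbb{Z}^2$ it comes from the recent preprint \cite{Ope26}, on which our results for $\mathbb{Z}^2$ therefore depend.
\end{remark}

One step of the proof also transfers \eqref{yao} to the square lattice. The existence of this limit is the hypothesis under which Damron, Hanson and Lam \cite{DHL23} remark that their law of large numbers extends to $\mathbb{Z}^2$.

\begin{theorem}\label{const}
The limit \eqref{yao} holds for critical Bernoulli FPP on $\mathbb{Z}^2$.
\end{theorem}

We do not prove convergence of boundaries as curves, which is the form of the prediction in \cite{Yao18}. We also leave the following case open.

\begin{question}
Suppose that the sum in \eqref{div} is finite. For which $F$ does the ball have a limit shape just before it becomes infinite?
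\end{question}

\subsection{Outline of the proof}
In Section \ref{comp} we show that at scale $2^k$ the metric $T$ lies between $a_{k+M}$ and $a_{k-M}$ times the Bernoulli metric. Here $a_k$ is the quantile of $F$ at correlation length $2^k$, and $M$ does not depend on $k$. The idea of rerouting Bernoulli geodesics through cheap closed edges comes from \cite{DHL23}, which builds on \cite{KSZ98}. We need it at the exact near-critical scale, and obtain this by a different argument.

In Section \ref{bern} we identify the shape of the Bernoulli ball. The ball lies in a domain exactly when the passage time to the boundary is large enough. For a large domain, the law of this time depends essentially only on the conformal radius. This leads to the formula by which Werner \cite{Wer08} characterized outer boundaries of Brownian loops.

Section \ref{fixed} passes to a deterministic time $t$. Since $F$ is arbitrary, $(a_k)$ may have large drops. Also, $t$ may fall at a moment when the ball has completed only part of a Bernoulli step. We exclude both possibilities by arguments of Littlewood--Offord and Sperner type.

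Positive constants $c,C$ may vary between occurrences.

\section{Notation and preliminaries}\label{pre}
We write the proofs for $\mathbb{Z}^2$. For $\mathbb{T}$, read ``site'' for ``edge'' and ``closed path'' for ``closed dual path''; a site joins two clusters if it is adjacent to both. We ignore the rounding of planar sets to the lattice. Paths need not be self-avoiding, and edges on them are counted with multiplicity. Write $\DD$ for the open unit disk, $\Lambda_r(x):=x+\Lambda_r$, $\Lambda(k):=\Lambda_{2^k}$ and $A_k:=\Lambda(k+1)\setminus\Lambda(k)$.

Give the edges i.i.d.\ uniform \textbf{labels} $U_e\in(0,1)$ and passage times $F^{-1}(U_e)$. An edge is $p$-open if $U_e\leq p$, and $p$-closed otherwise. ``Open'' and ``closed'' refer to $p=1/2$. Let $S(A,B)$ be the least number of closed edges on a path from $A$ to $B$.

Let $L(p)$ be the correlation length, and let $\pi(r)$ be the critical probability of four alternating arms from an edge to distance $r$. Besides the FKG and BK inequalities, we use the following classical facts; see \cite{Kes87,Nol08,Wer09}. The first three hold uniformly in $p\geq1/2$ and $1\leq r\leq R\leq CL(p)$, and $\alpha$ is a positive constant.
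\begin{enumerate}[(i)]
\item \emph{RSW.} Rectangles of size $R$ and bounded aspect ratio have $p$-open crossings, and $p$-closed dual crossings, with probability bounded below.
\item \emph{Four arms.} The probability of four alternating arms from radius $r$ to radius $R$ is comparable to $\pi(R)/\pi(r)$, which is at least $c(r/R)^{2-\alpha}$. Requiring the arms to be well separated and to land in prescribed places costs a constant factor.
\item \emph{Half-plane arms.} One arm of each type crosses a half-annulus of radii $r,R$ with probability at most $Cr/R$.
\item \emph{Six arms.} At $p=1/2$, six disjoint arms in the order open, closed, closed, open, closed, closed cross an annulus of radii $r,R$ with probability at most $C(r/R)^{2+\alpha}$.
\item \emph{Kesten's relation.} $(p-1/2)L(p)^2\pi(L(p))\asymp1$.
\end{enumerate}
By (ii) and (v) we can fix a nonincreasing sequence $p_k\in(1/2,1)$, $k\geq0$, with
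\begin{equation}\label{pk}
L(p_k)\asymp2^k,\qquad(p_k-1/2)\,4^k\pi(2^k)\asymp1 .
\end{equation}
Set $a_k:=F^{-1}(p_k)\in(0,\infty)$ for $k\geq0$, and $a_k:=\infty$ for $k<0$. A $p_k$-open edge costs at most $a_k$, and a $p_k$-closed edge costs at least $a_k$.

Call $A_k$ \textbf{blocked} if it contains a $p_k$-closed dual circuit around 0. These events are independent and have probability at least $c$. By duality, the value of $S$ across a topological rectangle is the maximal number of disjoint closed dual crossings in the other direction. So RSW and BK give $S$ a uniform exponential tail across rectangles of bounded aspect ratio, and hence across annuli with bounded ratio of radii.

We use the circuit decomposition of Kesten and Zhang \cite{KZ97}, as in \cite{Yao19}. Let $\mathcal{O}_k$ be the event that $A_k$ contains an open circuit around 0. On this event let $\CC_k$ be the innermost one, and let $T_k:=T(0,\CC_k)$. Given $\CC_k$ and the labels on and inside it, the labels outside it are i.i.d. Both $T$ and $S$ are additive over nested open circuits.

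\begin{theorem}[\cite{Smi01,CN06} for $\mathbb{T}$; \cite{Ope26} for $\mathbb{Z}^2$]\label{CI}
Let $R_1,\ldots,R_s$ be closed topological annuli with piecewise analytic boundaries, contained in a Jordan domain $V$. The joint law of the events that an open path joins the two boundary components of $nR_i$ converges as $n\to\infty$. The limit is the same for both lattices. It is unchanged if each $R_i$ is replaced by $f(R_i)$, where $f$ is a conformal map on $V$.
\end{theorem}

The cited papers prove convergence of all interface loops to CLE$_6$. The form above is the standard consequence for crossing events; see Section 2.3 of \cite{GPS13}. The loops in \cite{Ope26} are unoriented, but by self-duality their two possible colorings are equally likely in the limit.

Let $\CR(D)$ be the conformal radius of a simply connected domain $D$ seen from 0. The Brownian loop measure \cite{LW04} is $\int\!\!\int(2\pi s^2)^{-1}P_{z,s}\,ds\,d^2z$, where $P_{z,s}$ is the law of a bridge from $z$ to $z$ of duration $s$. Let $\mu$ be its image under filling, restricted to sets containing 0.

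\begin{theorem}[Proposition 3 and Section 4 of \cite{Wer08}]\label{wer}
There is $c_*>0$ such that, for all bounded simply connected domains $0\in D'\subset D$,
\[
\mu\{X:X\subset D,\ X\not\subset D'\}=c_*\log\frac{\CR(D)}{\CR(D')}.
\]
\end{theorem}

\section{Comparison with Bernoulli passage times}\label{comp}
In this section we compare $T$ with $S$ at a given scale. The main statement is Proposition \ref{sand}.

\subsection{Cheap contacts}
A \textbf{contact} of two open clusters is a closed edge joining them.

\begin{lemma}\label{contact}
For every $\eta>0$ there is $M$ such that, for all large $k$ and $r=2^k$, the following holds with probability at least $1-\eta$. If two distinct open clusters of $\Lambda_{4r}$ both meet $\partial\Lambda_{4r}$, and both meet $\Lambda_{2^{-M}r}(x)$ for some $x\in\Lambda_r$, then they have a $p_{k-M}$-open contact.
\end{lemma}

\begin{proof}
Fix a large integer $y$. We first find $y$ contacts far from each other, and then show by resampling that some contact is $p_{k-M}$-open.

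\emph{Step 1: many contacts.} Choose $1=\delta_0\gg\delta_1\gg\cdots\gg\delta_y$. By (iv) and a union bound over a grid of mesh $\delta_ir$, the probability that the six arms in (iv) cross $\Lambda_{\delta_{i-1}r/2}(x)\setminus\Lambda_{\delta_ir}(x)$ for some $x\in\Lambda_r$ is at most $C\delta_i^{-2}(\delta_i/\delta_{i-1})^{2+\alpha}$. We make the sum of these bounds less than $\eta/3$, and assume that none of these events occurs.

If $2^{-M}<\delta_y$, two clusters as in the statement cross all $y$ annuli around $x$. In a given annulus, one crossing from each cluster cuts it into two sectors. If the annulus contained no contact, every path between the two crossings would use at least two closed edges. Each sector would then contain two disjoint closed dual arms, giving six arms. So the clusters have $y$ contacts in $\Lambda_{2r}$ at mutual distances at least $\delta_yr$.

\emph{Step 2: separated squares.} Let $Q$ be a dyadic square with side $\rho$ and center $z$. In $\Lambda_{4\rho}(z)\setminus\Lambda_{2\rho}(z)$, explore all interfaces starting from the outer boundary until they leave the annulus. Let $\mathcal{F}(Q)$ be the unexplored component containing $Q$. If some interface crosses the annulus, this is a flower domain: its boundary consists of alternating open and closed \textbf{petals} with endpoints on $\partial\Lambda_{2\rho}(z)$. Call $Q$ \textbf{separated} if these endpoints, if there are any, are at mutual distances at least $\theta\rho$. By the separation lemma for flower domains (Section 3 of \cite{DM22}), there is an absolute $\theta>0$ such that every large square is separated with probability at least $127/128$.

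Fix a dyadic $\delta\leq\delta_y/10$, and consider the dyadic squares in $\Lambda_{2r}$ with sides $8^{-i}\delta r$, $0\leq i\leq I$. Nested squares have disjoint annuli. So the probability that some point lies in no separated square is at most $C\delta^{-2}64^I128^{-I}$. Choose $I$ to make this less than $\eta/3$. Call a separated square \textbf{maximal} if no larger square of the family containing it is separated. Maximal squares do not overlap. Choose $M$ with $2^{-M}\leq8^{-I}\delta$, and call an edge \textbf{cheap} if its label is in $(1/2,p_{k-M}]$.

Condition on the exploration of a separated square $Q$, and let $P,P'$ be distinct open petals. We claim that, with conditional probability at least an absolute constant $c_0>0$,
\begin{equation}\label{glue}
\begin{gathered}
\mbox{no two open petals are connected in $\mathcal{F}(Q)$, and a cheap edge}\\
\mbox{in $Q$ joins the open clusters of $P$ and $P'$ in $\mathcal{F}(Q)$.}
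\end{gathered}
\end{equation}
Indeed, count the closed edges of $Q$ that have open arms to $P$ and $P'$ and whose dual is connected to all closed petals. Any such edge separates the open petals from one another. By (ii) and the usual RSW and FKG gluing, each edge is counted with probability at least $c\pi(\rho)$. Two edges at distance $d$ are both counted with probability at most $C\pi(d)\pi(\rho)$, and (ii) gives $\sum_{|x|\leq\rho}\pi(|x|)\leq C\rho^2\pi(\rho)$. By the second moment method, the count exceeds $c\rho^2\pi(\rho)$ with probability at least $c$. Given all the states, closed edges are independently cheap with probability $2p_{k-M}-1$. This is at least $c/(\rho^2\pi(\rho))$ by \eqref{pk}, which proves the claim.

\emph{Step 3: counting.} A \textbf{crossing pair} consists of two distinct open clusters of $\Lambda_{4r}$ joining $\Lambda_{3r}$ to $\partial\Lambda_{4r}$. By RSW and BK, the expected number of crossing pairs is at most $C$. Call a maximal square $Q$ \textbf{marked} if some crossing pair has a cheap contact in $Q$ and has all its cheap contacts in $\Lambda_{5\rho}(z)$. One pair marks at most $C$ squares. Indeed, if $Q$ is the smallest of them, they all meet $\Lambda_{5\rho}(z)$, have side at least $\rho$, and do not overlap. Thus the expected number of marked squares is at most $C$.

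Call a maximal square $Q$ \textbf{eligible} if it has two open petals whose clusters in $\Lambda_{4r}\setminus\mathcal{F}(Q)$ are distinct, reach $\partial\Lambda_{4r}$, and have no cheap contact outside $\mathcal{F}(Q)$. Being maximal and eligible is determined by the exploration and the labels outside $\mathcal{F}(Q)$. If \eqref{glue} also holds for these two petals, then $Q$ is marked. So the expected number of eligible squares is at most $C/c_0$, regardless of $y$ and $I$.

Suppose that two clusters as in the statement have no cheap contact, and that the good events of Steps 1 and 2 hold. Their $y$ contacts lie in different maximal squares. Each of these squares is eligible: follow a path in each cluster from the contact to $\partial\Lambda_{4r}$, and take the last petal it visits. By Markov's inequality this has probability at most $C/(c_0y)$, which is less than $\eta/3$ for large $y$.
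\end{proof}

A \textbf{chain with $i$ gaps} is a curve made of $i+1$ pieces, each an open path or a single point, joined in order by $i$ line segments called gaps. In particular, a lattice path with $i$ closed edges is such a chain.

\begin{lemma}\label{repair}
Given $j\in\mathbb{N}$ and $\delta,\eta>0$, there is $M$ such that for all large $k$ the following holds with probability at least $1-\eta$. Let $\gamma\subset\Lambda(k)$ be a chain of diameter at least $\delta2^k$, with $i\leq j$ gaps of length at most $2^{k-M}$. Then $\gamma$ is within uniform distance $\delta2^k$, up to parametrization, of a lattice path with at most $i$ closed edges, all of them $p_{k-M}$-open. If the first (last) piece of $\gamma$ has diameter at least $\delta2^k$, the path has the same first (last) point.
\end{lemma}

\begin{proof}
Put $n=2^k$. We choose dyadic numbers $\delta\geq\delta_0\gg\cdots\gg\delta_{j+2}\geq2^{-M}$ in this order. Apply Lemma \ref{contact} at scale $\delta_ln/32$ to $O(\delta_l^{-2})$ translated boxes. Then, with probability at least $1-\eta$, the following holds for every $l\leq j+1$. Suppose that $x,x'\in\Lambda(k)$ lie on open paths of diameter at least $\delta_ln$, and that $|x-x'|\leq2(j+1)\delta_{l+1}n$. Then they are joined by a path of diameter at most $\delta_ln/2$ with at most one closed edge, and this edge is $p_{k-M}$-open.

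Since $\gamma$ has at most $j+1$ pieces, there is $l\leq j+1$ such that no piece has diameter in $[\delta_{l+1}n,\delta_ln)$. Keep the pieces of diameter at least $\delta_ln$. Each remaining stretch of $\gamma$ has diameter at most $2(j+1)\delta_{l+1}n$. Drop the initial and final stretches, and replace the others by the paths just described.
\end{proof}

\subsection{Stability below the correlation length}
The next lemma is a form of Kesten's near-critical stability; compare \cite{GPS18} and the use of Russo's formula in \cite{Yao19}.

\begin{lemma}\label{stab}
Given a dyadic $\delta\in(0,1)$ and $\eta>0$, there is $M$ such that, for all large $k$ and $n=2^k$, the following holds with probability at least $1-\eta$. Each $p_{k+M}$-open cluster of $\Lambda_n$ of diameter at least $6\delta n$ contains exactly one open cluster of diameter at least $\delta n$, called its core. It lies within distance $2\delta n$ of its core.
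\end{lemma}

\begin{proof}
Partition $\Lambda_n$ into squares of side $\delta n$, and raise $p$ from $1/2$ to $p_{k+M}$. Call a cluster large if its diameter is at least $\delta n$. Call the opening of an edge $e$ bad if it joins a large cluster $X$ to a cluster $X'$ which is either large or meets a square that $X$ does not meet.

Suppose that no opening is bad. Then large clusters never merge or enter new squares. A cluster that first becomes large after time $1/2$ has diameter at most $2\delta n+2$ at that moment, so its diameter stays below $6\delta n$. The conclusion follows.

Let $d$ and $d'$ be the distances, rounded up to at least 1, from $e$ to the nearest grid line and the nearest grid vertex. A bad opening gives four arms to distance $d/4$. Suppose $d<d'/16$. If $X'$ reaches distance $d'/4$ and the nearest line is not part of $\partial\Lambda_n$, there are four arms to distance $d'/4$. If it reaches that distance and the line is part of $\partial\Lambda_n$, there are arms of both types in a half-annulus with radii of order $d$ and $d'$. If it does not reach that distance, then $X$ avoids the square across the nearest line, and we get the same half-plane arms.

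Thus, given $U_e$, the opening is bad with probability at most $C(\pi(d')+\pi(d)d/d')$. In each square there are $O(dd')$ edges with given dyadic orders of $d$ and $d'$. By (ii), the sum of the bounds over $e$ is at most $C(\delta)n^2\pi(n)$. The expected number of bad openings is therefore at most
\[
C(\delta)(p_{k+M}-1/2)n^2\pi(n)\leq C(\delta)2^{-\alpha M}.\qedhere
\]
\end{proof}

\subsection{The comparison}
Let $X$ be a closed disk centered at 0, or a circuit around 0 together with its interior. The \textbf{Bernoulli ball} $K_i(X)$ is the union of $X$ and all paths that start on $X$, run outside it, and have at most $i$ closed edges. For $X=\CC_m$ and a given $M$ we define two variants, with $K_i^-\subset K_i\subset K_i^+$. In $K_i^-$ we also require the closed edges to be $p_{m-M}$-open. In $K_i^+$ we allow all paths with at most $i$ edges that are $p_{m+M}$-closed.

\begin{proposition}\label{sand}
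Given $L,j\in\mathbb{N}$ and $\delta,\eta\in(0,1)$, there are $M$ and $\varepsilon>0$ such that for all large $m$ the following holds with probability at least $1-\eta$. If $\mathcal{O}_m$ occurs, then for every open circuit $\CC\subset\Lambda(m+L)$ surrounding $\CC_m$,
\begin{equation}\label{sanda}
a_{m+M}S(\CC_m,\CC)\leq T(\CC_m,\CC)\leq a_{m-M}S(\CC_m,\CC),
\end{equation}
and for every $i\leq j$,
\begin{equation}\label{sandb}
\Fill N_{\varepsilon2^m}(K_i^+)\subset N_{\delta2^m}(\langle K_i^-\rangle).
\end{equation}
\end{proposition}

Both properties depend only on the labels outside $\Lambda(m)$, and both persist when $M$ is increased.

\begin{proof}
Each choice below excludes an event of probability at most $\eta/5$. Choose $L'>L$ so that at least $j+1$ of the annuli $A_{m+1},\ldots,A_{m+L'-1}$ are blocked, and put $n=2^{m+L'}$. Then $K_j^+\subset\Lambda_n$ if $M\geq L'$. Choose $j'\geq2j+1$ so that $S(\Lambda(m),\partial\Lambda_n)\leq j'$.

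Apply Lemma \ref{repair} in $\Lambda_n$ with $j'$ gaps and accuracy $\delta2^m/4$. Let $g\leq\delta2^m/4$ be an allowed gap length. Apply it again with accuracy $g/20$, and let $g'\leq g/20$ be an allowed gap length. Both lengths are fixed multiples of $2^m$. Finally apply Lemma \ref{stab} with squares of side at most $g'/20$. Take $M$ large enough for all three applications, and set $\varepsilon2^m=g/10$.

For the upper bound in \eqref{sanda}, take a path realizing $S(\CC_m,\CC)$. Add a tour of the circuit at each end, so that the end pieces are long, and apply Lemma \ref{repair}.

Next take a path in $\Lambda_n$ from $\CC_m$ to a point $y$, having $i\leq j'$ edges that are $p_{m+M}$-closed. These edges cut it into $p_{m+M}$-open subpaths. If the cluster of a subpath is large enough for Lemma \ref{stab}, replace the subpath by an open path in the core with nearby endpoints. Otherwise replace it by one of its points. We get a chain with $i$ gaps of length at most $g'$, ending within $g'$ of $y$. The first core contains $\CC_m$, so the chain may begin with a tour of $\CC_m$. If $y\in\CC$, it may likewise end with a tour of $\CC$.

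Lemma \ref{repair} turns this chain into a path with at most $i$ closed edges. The path starts on $\CC_m$ and ends within $g/10$ of $y$, or on $\CC$ if $y\in\CC$. This proves the lower bound in \eqref{sanda}. It also shows that $K_i^+\subset N_{g/10}(K_i)$ for $i\leq j$.

For \eqref{sandb} it now suffices to consider $z\in\Fill N_{g/5}(K_i)$ outside $\CC_m$. If $\dist(z,K_i)\leq\delta2^m/2$, apply Lemma \ref{repair} to a path from $\CC_m$ to the nearest point of $K_i$. This gives $\dist(z,K_i^-)\leq\delta2^m$.

Otherwise $N_{g/5}(K_i)$ separates $z$ from infinity. So some closed polygon winds around $z$, has sides of length at most $g$, and has its vertices $x_1,\ldots,x_s$ in $K_i$, on or outside $\CC_m$. Join a fixed point of $\CC_m$ to each $x_l$ by a path $\gamma_l$ in $K_i$ that begins with a tour of $\CC_m$ and has at most $i$ closed edges. Winding numbers add, so for some $l$ the loop formed by $\gamma_l$, the side $[x_l,x_{l+1}]$ and the reverse of $\gamma_{l+1}$ winds around $z$.

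This loop is a chain with at most $2i+1$ gaps, at distance more than $\delta2^m/4$ from $z$. Lemma \ref{repair} gives a lattice loop through $\CC_m$ with the same winding number and at most $2i+1$ closed edges, all $p_{m-M}$-open. Reading it from its two ends shows that it lies in $N_1(K_i^-)$. Hence $z\in\langle K_i^-\rangle$.
\end{proof}

\subsection{Tails and switches}
The next bound replaces moment assumptions on $F$. Recall that $a_k=\infty$ for $k<0$.

\begin{lemma}\label{tail}
For $m\geq0$ and $L\geq1$ there is a positive integer-valued function $Z$ of the labels such that $\EE Z^8\leq CL^8$ and
\[
T(\Lambda(m),\partial\Lambda(m+L))\leq Za_{m-Z}.
\]
\end{lemma}

\begin{proof}
Long crossings of nested, alternately horizontal and vertical $2^{k+1}\times2^k$ rectangles, $m\leq k<m+L$, join the two sets. So it suffices to cross one such rectangle in time $Za_{k-Z}$ with $\EE Z^8\leq C$, and to add up the variables $Z$.

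By the tail bound for $S$ and Lemma \ref{repair}, there is $M$ with the following property for all $l\geq M$. With probability as close to 1 as we wish, a $3\cdot2^l\times2^l$ rectangle has a long crossing, and transversal crossings of its two end squares, of total passage time at most $Ma_{l-M}$. (Apply the lemma to crossings of slightly longer and thinner rectangles.)

Such rectangles form a finite-range dependent percolation of high density. Take $l=k-i$. By a Peierls argument they yield a crossing of the large rectangle with probability at least $1-C\exp(-c2^i)$. This crossing costs at most $C4^iMa_{k-i-M}$. Let $i^*$ be the least $i\geq3$ for which it exists or $k-i<M$. Then $Z=C'4^{i^*}$ works for a large integer $C'$.
\end{proof}

\begin{lemma}\label{switch}
There are $c>0$ and $M_0\geq1$ with the following property. Let $M_0\leq l_1<\cdots<l_n$ be scales at mutual distances at least 4. The labels can be constructed from a $\sigma$-field $\mathscr{G}$ and independent fair coins $\xi_1,\ldots,\xi_n\in\{0,1\}$, independent of $\mathscr{G}$, so that:
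\begin{itemize}
\item[(i)] $\mathscr{G}$ declares each index active, independently, with probability at least $c$.
\item[(ii)] For active $i$, $\mathscr{G}$ determines open circuits around 0 in $A_{l_i}$ and $A_{l_i+2}$, and a number $x_i\in[a_{l_i+M_0},a_{l_i-M_0}]$. The labels between the circuits depend only on $\mathscr{G}$ and $\xi_i$. Between the circuits, $S=\xi_i$ and $T=\xi_ix_i$.
\item[(iii)] All other labels are $\mathscr{G}$-measurable.
\end{itemize}
\end{lemma}

\begin{proof}
Different scales use disjoint sets of edges, so consider one scale $l$. With probability at least $c_1$, both $A_l$ and $A_{l+2}$ contain open circuits around 0. Condition on the innermost one in $A_l$, the outermost one in $A_{l+2}$, and all labels not between them. The labels between them are i.i.d.

By RSW, each of the events $S=0$ and $S\geq1$ has conditional probability at least $c_1$. By BK, $\PP[S\geq2]\leq\PP[S\geq1]^2$ under the conditional law, so $S=1$ has conditional probability at least $c_1^2$. Apply \eqref{sanda} with $\eta=c_1^3/2$ to fix $M_0$, and put $c_2=c_1^3/4$. With probability at least $c_2$, the conditioning is such that both events
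\[
\{S=0\}\quad\mbox{and}\quad\{S=1,\ a_{l+M_0}\leq T\leq a_{l-M_0}\}
\]
have conditional probability at least $c_2$.

In that case the conditional law is $c_2Q_0+c_2Q_1+(1-2c_2)Q$, where $Q_0,Q_1$ are the laws conditioned on these two events. With probability $2c_2$, declare the index active, put a sample from each of $Q_0,Q_1$ in $\mathscr{G}$, and let the coin select one. In all other cases, sample the labels directly as part of $\mathscr{G}$.
\end{proof}

This gives a coupling of Mineka type, which removes one closed edge from the passage time.

\begin{lemma}\label{couple}
For $\eta>0$ there is $W$ such that for all $m\geq M_0$ there is a Markov kernel on the labels in $\Lambda(m+W)\setminus\Lambda(m+1)$ that preserves their law and succeeds with probability at least $1-\eta$. Success means that labels change only between two open circuits around 0 in this annulus, and that the pair $(S,T)$ between these circuits changes from $(1,x)$, with $x\geq a_{m+W}$, to $(0,0)$.
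\end{lemma}

\begin{proof}
Use Lemma \ref{switch} with $l_i=m+4i$ and $W=4n+M_0+3$. Given $\mathscr{G}$, suppose there are $n'$ active coins. Change a uniformly chosen active coin from 1 to 0, if there is one. At a vector with $s\geq1$ ones, the law of the new coins has density $(n'-s)/(s+1)$ with respect to the uniform law. So the two laws are at total variation distance $O(1/\sqrt{n'})$. Correct the new coins by a maximal coupling to make them exactly uniform. For large $n$ this coupling of two label fields succeeds with probability at least $1-\eta$. Take the conditional law of the second field given the first.
\end{proof}

\section{The Bernoulli ball}\label{bern}
In this section we show that $K_j(X)$ has approximately the law $\nu$ when $j$ is large, whatever the source $X$.

\subsection{Conformal invariance of passage times}
Let $U,V$ be Jordan domains with $0\in U$ and $\overline U\subset V$. A \textbf{$j$-barrier} is a set of $j$ disjoint closed annuli in $V\setminus\overline U$ that surround $U$ and have piecewise analytic boundaries. For a finite family of $j$-barriers, consider the event that in at least one of them, after dilation by $n$, no annulus is crossed by an open path. Its probability converges by Theorem \ref{CI}. Let $g_j(U,V)$ be the supremum of these limits over all finite families.

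This function decreases in $U$ and increases in $V$. By Theorem \ref{CI}, it is the same for both lattices, and $g_j(f(U),f(V))=g_j(U,V)$ for conformal maps $f$ of $V$ onto a Jordan domain with $f(0)=0$.

\begin{lemma}\label{conf}
If $0\in U'$, $\overline{U'}\subset U$ and $\overline V\subset V'$, then all limit points of $\PP[S(n\overline U,(nV)^c)\geq j]$ as $n\to\infty$ lie between $g_j(U,V)$ and $g_j(U',V')$.
\end{lemma}

\begin{proof}
The lower bound is immediate. For the upper bound, scale the lattice by $1/n$. Let $4\delta$ be less than both $\dist(U',U^c)$ and $\dist(V,(V')^c)$, and let $\varepsilon\ll\delta$. By compactness in the Hausdorff metric, there is a finite family of closed Jordan polygons with the following property. For every connected compact $X\subset\overline{V'}$, some member $P(X)$ contains $N_\varepsilon(X)$ and has its boundary in $N_{2\varepsilon}(X)$.

Start with $P_1=P(\overline{U'})$. Let $X_i$ be the union of $P_i$ and the open paths meeting it. As long as $X_i\subset N_{2\delta}(\overline V)$, set $P_i'=P(X_i)$ and $P_{i+1}=P(P_i')$. If this inclusion holds for all $i\leq j$, the annuli between $P_i$ and $P_i'$ form an uncrossed $j$-barrier for $(U',V')$. It belongs to a finite family that does not depend on $n$.

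Otherwise, trace the construction backwards from the first failure. We obtain a chain from $N_{2\varepsilon}(\overline{U'})$ to the boundary of $N_{2\delta}(\overline V)$, with at most $j-1$ gaps of length at most $5\varepsilon$. Lemma \ref{repair} then gives a path from $U$ to $V^c$ with at most $j-1$ closed edges, except on an event whose probability is arbitrarily small for small $\varepsilon$ and large $n$.
\end{proof}

\subsection{Identification of the limit}
Let $\Phi$ be the algebra of continuous functions $\varphi$ on $\mathcal{K}$ with $\varphi(X)=\varphi(\Fill X)$. For $|z|>1$, let $\varphi_z(X)$ be the value at $z$ of the Green function of $\mathbb{C}\setminus\Fill X$ with pole at infinity. By Carath\'eodory's kernel theorem, $\varphi_z\in\Phi$. Countably many of these values determine the exterior Riemann map, and hence $\Fill X$. A countable separating family of Borel functions on a standard Borel space generates its $\sigma$-field. So \emph{a law on full sets is determined by the integrals of the functions in $\Phi$}.

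\begin{proposition}\label{shape}
For every $\varphi\in\Phi$,
\[
\lim_{j\to\infty}\limsup_{m\to\infty}\ \sup_{\CC}\big|\EE\varphi(K_j(\CC))-\nu(\varphi)\big|=0,
\]
where the supremum is over deterministic circuits around 0 in $A_m$.
\end{proposition}

\begin{proof}
\emph{Step 1: a disk as source.} Put $K_{j,n}:=K_j(n\overline\DD)/n$. For a bounded set $D$ with 0 in its interior, define
\[
\psi_D(X):=\int_{\mathbb{R}}\big(\mathbf{1}\{X\subset e^uD\}-\mathbf{1}\{X\subset e^u\DD\}\big)\,du .
\]
This function is bounded and invariant under scaling of $X$. We claim that for every Jordan domain $D\ni0$,
\begin{equation}\label{psi}
\lim_{j\to\infty}\limsup_{n\to\infty}\big|\EE\psi_D(K_{j,n})-\log\CR(D)\big|=0 .
\end{equation}

Let $g(u):=g_{j+1}(\DD,e^u\DD)$, a nondecreasing function of $u>0$. Counting blocked annuli gives $\PP[K_{j,n}\not\subset e^u\DD]\leq C(j)e^{-cu}$, uniformly in $n$. By Lemma \ref{conf}, $g(u)\to1$ as $u\to\infty$. For fixed $u$, the tail bound for $S$ shows that both $g(u)$ and $\sup_{n\geq1}\PP[K_{j,n}\subset e^uD]$ tend to 0 as $j\to\infty$.

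Fix $\beta>0$. Consider the Riemann map from $e^uD$ onto $e^u\CR(D)\DD$ that fixes 0 and has derivative 1 there. It tends to the identity on $2\DD$ as $u\to\infty$. The same is true for a Jordan domain containing $\overline D$ whose conformal radius is as close to $\CR(D)$ as we like. So Lemma \ref{conf} and conformal invariance give $u_0=u_0(D,\beta)$ such that, for $u\geq u_0$ and all $j$, the limit points of $\PP[K_{j,n}\subset e^uD]$ lie in
\[
\big[g(u+\log\CR(D)-\beta),\ g(u+\log\CR(D)+\beta)\big].
\]
This also applies to $D=\DD$. For fixed $b,b'>-u_0$,
\[
\int_{u_0}^\infty\big(g(u+b)-g(u+b')\big)\,du=b-b'-\int_{u_0+b'}^{u_0+b}g(u)\,du,
\]
which tends to $b-b'$ as $j\to\infty$. The range $u<u_0$ contributes nothing in this limit. By Fatou's lemma, the expression in \eqref{psi} is at most $2\beta$, proving the claim.

\emph{Step 2: Werner's characterization.} Let $j\to\infty$, and let $n=n(j)$ grow so fast that $\EE\psi_D(K_{j,n})\to\log\CR(D)$ for all polygonal Jordan domains $D\ni0$ with rational vertices. Let $K$ be a subsequential limit in law of $K_{j,n}/\rad K_{j,n}$. We show that $\Fill K$ has law $\nu$.

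On $\mathcal{K}$, the function $\psi_D$ is lower semicontinuous for open $D$ and upper semicontinuous for closed $D$. Exhaust a bounded simply connected domain $D\ni0$ by rational polygons with $\overline{D_s}\subset D_{s+1}$. Then
\[
\EE\psi_{D_s}(K)\leq\log\CR(D_s)\leq\EE\psi_{\overline{D_s}}(K)\leq\EE\psi_{D_{s+1}}(K),
\]
and so $\EE\psi_D(K)=\log\CR(D)$. Therefore the measure $\mathfrak{m}:=\int\PP[e^{-u}\Fill K\in\cdot\,]\,du$ satisfies the formula of Theorem \ref{wer} with constant 1.

Let $\mathfrak{m}_\nu$ be built in the same way from $\nu$. Substituting $z=-\sqrt s\,w$ in the loop measure gives
\[
\mu(f)=\int_0^\infty\frac{ds}{2\pi s}\,\EE\int_{\mathcal{B}}f\big(\sqrt s(\mathcal{B}-w)\big)\,d^2w .
\]
So $\mathfrak{m}_\nu$ is a multiple of $\mu$ and satisfies the same formula. Taking two concentric disks shows that its constant is also 1.

We conclude as in \cite{Wer08}. Restrict both measures to full connected sets $X\ni0$ with $X\not\subset\rho\DD$. They give the same finite mass to each event $\{X\subset D\}$: take $D'$ to be the component of $D\cap\rho\DD$ containing 0. These events are stable under intersection, and countably many of them exhaust the space and separate its points. Hence the restrictions agree for every $\rho$, and $\Fill K$ has law $\nu$. Since $n(j)$ could be any sufficiently fast sequence,
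\begin{equation}\label{disk}
\lim_{j\to\infty}\limsup_{n\to\infty}|\EE\varphi(K_{j,n})-\nu(\varphi)|=0 .
\end{equation}

\emph{Step 3: a general source.} Let $X$ be either $\CC$ or the disk $X_0:=2^m\overline\DD$. Apply Lemma \ref{couple}. If it succeeds and $j>S(X_0,\partial\Lambda(m+W))$, then the old $\Fill K_j(X)$ equals the new $\Fill K_{j-1}(X)$. Consequently
\begin{equation}\label{shift}
\lim_{j\to\infty}\limsup_{m\to\infty}\sup_X\big|\EE\varphi(K_j(X))-\EE\varphi(K_{j-1}(X))\big|=0 .
\end{equation}

Let $\CC'$ be the first circuit $\CC_k$ with $k>m$, and put $Y:=S(X_0,\CC')$. The variables $Y$ are tight in $m$. Let $\zeta:=Y-S(\CC,\CC')\in[0,Y]$, counting only edges outside $\CC$ in the second term. For $j\geq Y$, additivity gives
\[
\Fill K_j(\CC)=\Fill K_{j+\zeta}(X_0).
\]
So, on $\{j\geq Y\}$, the averages of $\varphi(K_i(\CC))$ and of $\varphi(K_i(X_0))$ over $j\leq i<j+s$ differ by at most $2\|\varphi\|_\infty\min(1,Y/s)$. Take expectations, use \eqref{disk} and \eqref{shift}, and then let $s\to\infty$.
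\end{proof}

\section{The ball at a fixed time}\label{fixed}
In this section we prove Theorem \ref{main}. Let $\kappa=\kappa(t)$ be the largest $k$ with $T(0,\partial\Lambda(k))\leq t$. It is finite by assumption, and it tends to infinity almost surely.

\subsection{The configuration near the front}
For integers $m\geq0$ and $z\geq1$, define the event
\[
G_m(z):=\mathcal{O}_m\cap\{0\leq t-T_m\leq za_{m-z}\}.
\]

\begin{lemma}\label{renew}
(i) For all $t$ and $z$, we have $\sum_m\PP[G_m(z)]\leq Cz^2$.

(ii) Fix $z,L$ and $\varepsilon>0$. The sum of $\PP[G_m(z)]$ over those $m\geq\max(z,L)$ with $a_{m-L}>(1+\varepsilon)a_{m+L}$ tends to 0 as $t\to\infty$.
\end{lemma}

\begin{proof}
Let $h(k)$ be the number of distinct values of $\lfloor\log_2a_i\rfloor$ for $0\leq i\leq k$. Its increments are 0 or 1. If $h(k)=h(k')$ then $a_k\leq2a_{k'}$, and if $h(k')\geq h(k)+3$ then $a_{k'}\leq a_k/4$. We first show that, for all $t$ and $m\geq z$,
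\begin{equation}\label{LO}
\PP[G_m(z)]\leq Cz\,e^{-ch(m-z)}.
\end{equation}

Let $l_i$ be the first scale at which $h=i(2M_0+3)$. Apply Lemma \ref{switch} to those $l_i$, $i\geq1$, with $(i+1)(2M_0+3)\leq h(m-z)$. Each active $x_i$ is at most a quarter of the previous one, and all are at least $a_{m-z}$. So their subset sums differ pairwise by at least $\frac23a_{m-z}$. The event $\mathcal{O}_m$ belongs to $\mathscr{G}$, and on it $T_m-\sum\xi_ix_i$ is $\mathscr{G}$-measurable. Hence, given $\mathscr{G}$, at most $3z$ values of the active coins produce $G_m(z)$. The number of active coins dominates a binomial variable, so \eqref{LO} follows.

(i) Choose $z'=C_1z$ so that, with probability at least $1/2$, more than $2z$ of the annuli $A_{m+1},\ldots,A_{m+z'-1}$ are blocked. This event is independent of $G_m(z)$. If $h(m-z)=h(m+z')$, each blocked annulus costs at least $a_{m-z}/2$. Then
\[
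\PP[G_m(z)]\leq2\PP[m\leq\kappa<m+z'],
\]
so these $m$ contribute at most $2z'$. Of the other $m\geq z$, at most $z+z'$ share a given value of $h(m-z)$. They contribute at most $Cz^2$ by \eqref{LO}. The terms with $m<z$ contribute at most $z$.

(ii) The sequence $(a_k)$ is monotone and varies by a factor of at most 2 on each level set of $h$. So the sum has at most $C(z,L,\varepsilon)$ terms for each value of $h(m-z)$. Each term tends to 0 as $t\to\infty$, and \eqref{LO} allows dominated convergence.
\end{proof}

The next lemma says that events which are rare at a deterministic scale are also rare at the scale $\kappa$.

\begin{lemma}\label{typ}
Fix $L\geq0$.

(i) If each event $E_k$ depends only on the labels outside $\Lambda(k-L)$, then
\[
\limsup_{t\to\infty}\PP[E_\kappa]\leq C(L)\limsup_{k\to\infty}\PP[E_k]^{1/4}.
\]

(ii) For $\eta>0$ there is $z_0$ such that, for large $t$, with probability at least $1-\eta$ the event $G_m(z_0)$ occurs for some $m\in[\kappa-L-z_0,\kappa-L)$.
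\end{lemma}

\begin{proof}
With probability tending to 1 there is a largest $m<\kappa-L$ for which $\mathcal{O}_m$ occurs. Write $\kappa=m+L+s$, where $s\geq1$.

Fix $m$ and $s$, and put $k=m+L+s$. On $\mathcal{O}_m$, resample the labels on and inside $\CC_m$. The resulting field is i.i.d., and is independent of $\CC_m$ and the original labels on and inside it. Let $Z$ be the variable of Lemma \ref{tail} for this field and the passage from $\Lambda(m)$ to $\partial\Lambda(k+1)$. A crossing uses only original labels after its last visit to $\CC_m$. So on $\{\kappa=k\}$,
\[
0\leq t-T_m<T(\CC_m,\partial\Lambda(k+1))\leq Za_{m-Z},
\]
that is, $G_m(Z)$ occurs.

The events $\{Z=z\}$, $E_k$ and $\bigcap_{m<i<m+s}\mathcal{O}_i^c$ are determined by the resampled field. Let $\eta>\limsup_k\PP[E_k]$. For large $k$, their probabilities are at most $C(L+s)^8z^{-8}$, $\eta$ and $Ce^{-cs}$. Bound the probability of their intersection by H\"older's inequality, and sum over $m$ using Lemma \ref{renew}(i). This gives
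\[
\limsup_{t\to\infty}\PP[E_\kappa]\leq\sum_{s,z\geq1}Cz^2\,(L+s)^4z^{-4}\,e^{-cs/4}\,\eta^{1/4}\leq C(L)\eta^{1/4}.
\]
For (ii), omit $E_k$ and sum only over $\max(s,z)>z_0$. The result is small for large $z_0$, and $G_m(z)$ increases in $z$.
\end{proof}

For $R\in\mathbb{N}$, let $\iota_R$ be the least $m$ such that $\mathcal{O}_m$ occurs and $0\leq t-T_m\leq Ra_m$. Set $\iota_R=\infty$ if there is none. The event $\{\iota_R=m\}$ is determined by $\CC_m$ and the labels on and inside it. Also $\iota_R\to\infty$ as $t\to\infty$, and $\iota_R\leq\kappa$ when $\iota_R$ is finite.

\begin{lemma}\label{stop}
As $t\to\infty$:
\begin{itemize}
\item[(i)] For each $L$, $a_{\kappa-L}/a_{\kappa+L}\to1$ in probability.
\item[(ii)] For each $L$ and $\eta>0$ there is $R$ with $\liminf\PP[\iota_R\leq\kappa-L]\geq1-\eta$.
\item[(iii)] For each $R$ and $\eta>0$ there is $L$ with $\limsup\PP[\iota_R<\kappa-L]\leq\eta$.
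\end{itemize}
\end{lemma}

\begin{proof}
Take the index $m$ from Lemma \ref{typ}(ii). By Lemma \ref{renew}(ii), the ratio $a_{m-L'}/a_{m+L'}$ tends to 1 in probability for each fixed $L'$. This gives (i), and it gives (ii) with $R=2z_0$.

For (iii), write $\iota=\iota_R$ and suppose it is finite. Since $G_\iota(R)$ occurs, Lemma \ref{renew}(ii) shows that $a_{\iota+L}\geq a_\iota/2$ outside an event of vanishing probability. The annuli $A_{\iota+1},\ldots,A_{\iota+L-1}$ carry i.i.d.\ labels. For large $L$, more than $2R$ of them are blocked with probability at least $1-\eta$. Then $\kappa<\iota+L$.
\end{proof}

\subsection{Absence of ties}
Fix integers $b,M\geq1$. Call $k\geq M$ a \textbf{tie} if $\mathcal{O}_k$ occurs and
\begin{equation}\label{tie}
b\,a_{k+M}\leq t-T_k<b\,a_{k-M}.
\end{equation}
At a tie, Proposition \ref{sand} does not tell us whether the remaining time pays for $b$ closed edges.

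\begin{proposition}\label{notie}
The probability that a tie exists tends to 0 as $t\to\infty$.
\end{proposition}

\begin{proof}
We construct many copies of the configuration, of which typically at most one has a tie. Fix $n\in\mathbb{N}$ and $\eta>0$. We choose constants in order, so that each of the following conditions excludes probability at most $\eta$ for large $t$.

By Lemma \ref{renew}(ii), with probability tending to 1 every tie satisfies $a_{k-M}\leq2a_k$, and hence $k\geq\iota_{2b}$. So Lemma \ref{stop}(iii) gives $L_0$ for which
\begin{itemize}
\item[(R1)] every tie lies in $[\kappa-L_0,\kappa]$.
\end{itemize}
Combine Lemma \ref{typ}(i) with the tail bound for $S$, with blocked annuli, and with \eqref{sanda}. This gives in turn $J$, $L_1$ and $M'\geq L_0$ for which
\begin{itemize}
\item[(R2)] $S(\Lambda(\kappa-L_0),\partial\Lambda(\kappa+2M+1))<J$;
\item[(R3)] $S(\Lambda(\kappa+1),\partial\Lambda(\kappa+L_1))>nJ$;
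\item[(R4)] $T(\CC_k,\CC_{k'})\leq a_{\kappa-M'}S(\CC_k,\CC_{k'})$ whenever $\kappa-L_0\leq k\leq\kappa$, $k<k'\leq\kappa+L_1$ and both circuits exist.
\end{itemize}
Take $W$ from Lemma \ref{couple} with error $\eta/(nJ)$. Lemma \ref{stop} gives $R$ and $L_2$ for which $\iota:=\iota_R$ satisfies
\begin{itemize}
\item[(R5)] $\iota\geq M_0$ and $M'+W\leq\kappa-\iota\leq L_2$.
\end{itemize}
On (R1) and (R5), use \eqref{sanda} and Lemma \ref{typ}(i) once more. For a suitable constant $M''$, with high probability every tie $k$ satisfies
\[
\big(S(\CC_\iota,\CC_k)+b\big)a_{\iota+M''}\leq t-T_\iota\leq\big(S(\CC_\iota,\CC_k)+b\big)a_{\iota-M''}.
\]
Since $t-T_\iota\leq Ra_\iota$, Lemma \ref{stop}(i) then lets us require that
\begin{itemize}
\item[(R6)] $|S(\CC_\iota,\CC_k)+b-(t-T_\iota)/a_\iota|<1/2$ for every tie $k$.
\end{itemize}
Call a configuration \textbf{regular} if it satisfies (R1)--(R6).

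Let $\omega_0$ be the original configuration. For $1\leq i\leq n$, obtain $\omega_i$ from $\omega_{i-1}$ by applying the kernel of Lemma \ref{couple} $J$ times with $m=\iota$. Do nothing if $\iota<M_0$ or $\iota=\infty$. The kernel acts outside $\Lambda(\iota+1)$. So every $\omega_i$ has the original law, and all of them have the same $\iota$ and $T_\iota$. With probability at least $1-\eta$, no application fails. We claim that in this case at most one $\omega_i$ is regular and has a tie.

Suppose that $\omega_i$ and $\omega_{i'}$, with $i<i'$, are regular and have ties $k$ and $k'$. Write $S,T,\kappa$ for quantities in $\omega_i$, and $S',T'$ for those in $\omega_{i'}$. Put $s=(i'-i)J\in[J,nJ]$. By (R1) and (R5) we have $k,k'\geq\iota+W$, so $\CC_k$ and $\CC_{k'}$ are common to both configurations. Moreover,
\[
S'(\CC_\iota,\CC_{k'})=S(\CC_\iota,\CC_{k'})-s,\qquad T'_{k'}\leq T_{k'}-s\,a_{\iota+W}.
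\]
Condition (R6) in both configurations gives $S'(\CC_\iota,\CC_{k'})=S(\CC_\iota,\CC_k)$. Therefore $k'>k$ and $S(\CC_k,\CC_{k'})=s$. Now (R2) gives $k'>\kappa+2M\geq k+2M$, and (R3) gives $k'<\kappa+L_1$. By (R4) and (R5),
\[
T'_{k'}\leq T_k+s\,a_{\kappa-M'}-s\,a_{\iota+W}\leq T_k .
\]
Hence
\[
t-T'_{k'}\geq t-T_k\geq b\,a_{k+M}\geq b\,a_{k'-M},
\]
which contradicts \eqref{tie} for $k'$ in $\omega_{i'}$. This proves the claim.

Taking expectations, $(n+1)(\PP[\mbox{a tie exists}]-7\eta)\leq1$ for large $t$. As $n$ and $\eta$ were arbitrary, the proof is complete.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
\begin{proof}
Fix $\varphi\in\Phi$ with $|\varphi|\leq1$, and $\eta>0$. Let $\delta\in(0,1)$ be so small that $\varphi$ varies by at most $\eta$ over Hausdorff distance $4\delta$. Choose $j_0$ so that the $\limsup$ in Proposition \ref{shape} is less than $\eta$ for all $j\geq j_0$. Choose $L$ so that, with probability at least $1-\eta$, more than $j_0$ of any given $L-1$ annuli are blocked. By Lemma \ref{stop}, there are $R$ and $L'$ such that $\iota:=\iota_R$ satisfies $L\leq\kappa-\iota\leq L'$ with probability at least $1-\eta$ for large $t$.

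By Proposition \ref{sand} and Lemma \ref{typ}(i), there are $M$ and $\varepsilon$ such that, outside a further event of probability $\eta$, the inclusion \eqref{sandb} holds for $m=\iota$ and all $i\leq R$. Define
\[
j:=\lfloor(t-T_\iota)/a_{\iota-M}\rfloor\leq R .
\]
This index is determined by $\CC_\iota$ and the labels on and inside it. The ball has crossed $A_{\iota+1},\ldots,A_{\iota+L-1}$. So, outside another event of probability $\eta$, we have $t-T_\iota\geq(j_0+1)a_{\iota+L}$. Lemma \ref{stop}(i) then gives $j\geq j_0$ outside an event of vanishing probability.

Apply Proposition \ref{notie} with $b=1,\ldots,R+1$. Outside an event of vanishing probability,
\[
j\,a_{\iota-M}\leq t-T_\iota<(j+1)\,a_{\iota+M}.
\]
The first inequality shows that every path defining $K_j^-$ is covered by time $t$. The second shows that every site of $B(t)$ lies in $K_j^+$. Thus
\[
\langle K_j^-\rangle\subset H(t)\subset\langle K_j^+\rangle .
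\]
The same inclusions hold for $\langle K_j(\CC_\iota)\rangle$. Also $2^\iota\leq\rad H(t)\leq2^{\iota+L'+2}$. Write $\widehat H(t):=H(t)/\rad H(t)$ and $\varepsilon':=\varepsilon2^{-L'-3}$. By \eqref{sandb}, for large $t$, with probability at least $1-4\eta$ we have $j_0\leq j\leq R$ and
\begin{gather}
|\varphi(H(t))-\varphi(K_j(\CC_\iota))|\leq\eta,\label{f1}\\
\Fill N_{\varepsilon'}(\widehat H(t))\subset N_\delta(\widehat H(t)).\label{f2}
\end{gather}

Condition on $\iota$, on $\CC_\iota$ and on the labels on and inside it. Then $j$ is fixed and the outer labels are i.i.d. Since $\iota\to\infty$ and only finitely many $j$ occur, Proposition \ref{shape} and \eqref{f1} give
\[
\limsup_{t\to\infty}|\EE\varphi(H(t))-\nu(\varphi)|\leq C\eta .
\]
Hence every subsequential limit $H$ of $\widehat H(t)$ satisfies $\EE\varphi(H)=\nu(\varphi)$ for all $\varphi\in\Phi$.

It remains to show that $H$ is full. Suppose that sets $X_n\in\mathcal{K}$ satisfy \eqref{f2} and converge to $X$. For large $n$ we have $X\subset N_{\varepsilon'}(X_n)$, so $\Fill X\subset N_\delta(X_n)$. Therefore $\Fill X\subset N_\delta(X)$. By the portmanteau theorem,
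\[
\PP[\Fill H\subset N_\delta(H)]\geq1-4\eta .
\]
Since $\eta$ and $\delta$ can be arbitrarily small, $H$ is almost surely full. The algebra $\Phi$ determines laws on full sets, so $H$ has law $\nu$. The compactness of $\mathcal{K}$ completes the proof.
\end{proof}

\section{The time constant on the square lattice}
\begin{proof}[Proof of Theorem \ref{const}]
Let $U=(-1,1)^2$. For an integer $w\geq3$, set
\[
\sigma(w):=\sum_{j\geq1}g_j(U,2^wU).
\]
This number is the same for both lattices. On either lattice, let $X_i:=S(\Lambda(iw),\partial\Lambda((i+1)w))$. These variables are independent and have uniform exponential tails. By Lemma \ref{conf}, the limit points of $\EE X_i$ lie in $[\sigma(w),\sigma(w+2)]$.

Optimal crossings of consecutive annuli can be joined using a circuit in $A_{iw-1}$, a circuit in $A_{iw}$, and a path crossing both of these annuli. Let $Y_i$ be the least number of closed edges in such a connector. A connector can be built from a bounded number of rectangle crossings. So the $Y_i$ are independent and have exponential tails, uniformly in $i$ and $w$. We have
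\[
\sum_{i<k}X_i\leq S(0,\partial\Lambda(kw))\leq C+\sum_{i<k}X_i+\sum_{1\leq i<k}Y_i .
\]
By the strong law of large numbers and monotonicity in $n$, almost surely all limit points of $S(0,\partial\Lambda_n)/\log_2n$ lie in
\[
\left[\frac{\sigma(w)}{w},\ \frac{\sigma(w+2)+C}{w}\right].
\]
On $\mathbb{T}$, this and \eqref{yao} show that $\sigma(w)/w\to\log2/(2\sqrt3\pi)$. Letting $w\to\infty$ in the same statement on $\mathbb{Z}^2$ proves the theorem.
\end{proof}

\end{document}
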